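\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}
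\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Almost nonnegative curvature operator\\ and the sign of the Euler number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(X,g)$ be a compact Riemannian manifold of even dimension $n$ and diameter at most $D$, and suppose that the sum of the lowest $k$ eigenvalues of its curvature operator is at least $-\ep(n)D^{-2}$. We prove that $\chi(X)\geq0$ if $k\leq n/2$, with no assumption on the cohomology, the volume, or an upper curvature bound. This answers Question 4.6 of Herrmann, Sebastian and Tuschmann in every dimension. For all sufficiently large $n$ we obtain the same conclusion in the optimal range $k\leq n-1$, which answers a question of Huang and Tan in those dimensions. The second result rests on a new estimate for the Weitzenb\"ock curvature. That estimate also shows that, for large $n$, a compact oriented $n$-manifold with $(n-2)$-positive curvature operator is a rational homology sphere.
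\end{abstract}

\section{Introduction}

Let $(X,g)$ be a compact connected $n$-dimensional Riemannian manifold without boundary, and let $\la_1\leq\cdots\leq\la_{\binom n2}$ be the eigenvalues of its curvature operator. Lower bounds for these eigenvalues restrict the topology of $X$. By Meyer \cite{Mey}, an oriented $X$ with $\la_1>0$ is a rational homology sphere. If $\la_1\geq0$, then the Chern--Gauss--Bonnet integrand is nonnegative, and hence $\chi(X)\geq0$ (see \cite{BK}).

One says that $X$ has almost nonnegative curvature operator (ANCO) if for every $\ep>0$ it carries a metric with $\la_1\cdot\diam^2\geq-\ep$. Herrmann, Sebastian and Tuschmann \cite{HST} found simply connected ANCO manifolds which have no metric with $\la_1\geq0$. They asked whether the sign of the Euler number survives.

\medskip
\noindent\textbf{Question A} (\cite[Question 4.6]{HST}). Is $\chi(X)\geq0$ for every ANCO manifold $X$?
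\medskip

The curvature operator is called $k$-positive if $\la_1+\cdots+\la_k>0$. Petersen and Wink \cite{PW} showed that, for $p\leq n/2$, the sum of the lowest $n-p$ eigenvalues controls the Bochner formula on $p$-forms. Accordingly, we denote by $\mathfrak X_n(k,\ep)$ the class of compact connected Riemannian $n$-manifolds such that, for some $D>0$,
\begin{itemize}
\item $\diam(X,g)\leq D$;
\item $\la_1+\cdots+\la_k\geq-\ep D^{-2}$ at every point.
\end{itemize}

Let $n=2m$ and let $\ep$ be small in terms of $n$. Building on work of Chen \cite{Che}, Huang and Tan \cite{HT} proved that if $b_1(X)\neq0$, then $\chi(X)=0$ for $X\in\mathfrak X_n(m,\ep)$, and $(-1)^m\chi(X)\geq0$ for $X\in\mathfrak X_n(m+1,\ep)$. They answered Question A for $n=4$ and raised a stronger question.

\medskip
\noindent\textbf{Question B} (\cite{HT}). Is $\chi(X)\geq0$ for every $X\in\mathfrak X_n(n-1,\ep)$ when $\ep$ is small?
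\medskip

Huang and Zhang \cite{HZ} gave related vanishing results under integral curvature bounds. Cai \cite{Cai}, following Chen, Ge and Han \cite{CGH}, obtained $\chi(X)=0$ for $k=m$ when $\pi_1(X)$ is infinite. Cai also answered Question A under the additional assumption of a uniform upper bound on the curvature operator. Our main result needs none of these additional assumptions. Throughout, $n_0$ is an absolute constant.

\begin{theorem}\label{T1}
For every even $n=2m\geq4$ there is $\ep(n)>0$ such that every $X\in\mathfrak X_n(k,\ep(n))$ satisfies
$$\chi(X)\geq0$$
in each of the following cases:\\
(1) $k\leq m$, or $m$ is even and $k=m+1$;\\
(2) $k\leq n-1$ and $n\geq n_0$.
\end{theorem}

The Euler number vanishes in odd dimensions, and surfaces are covered by the Gauss--Bonnet formula. So the case $k=1$ settles Question A.

\begin{corollary}
Every compact manifold with almost nonnegative curvature operator has nonnegative Euler number.
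\end{corollary}

\begin{remark}
The range $k\leq n-1$ in (2) is optimal. The $n$-positive curvature operators form an open convex $O(n)$-invariant cone which contains the curvature operator of $S^{n-1}\times\R$. By Hoelzel's surgery theorem \cite{Hoe}, such a curvature condition is preserved under connected sums. Thus $(S^1\times S^{n-1})\#(S^1\times S^{n-1})$ has a metric in $\mathfrak X_n(n,0)$, while its Euler number is $-2$.
\end{remark}

For infinite fundamental group we have the following statement. Part (1) is the result of \cite{HT,Cai}, and part (2) is in \cite{HT} when $b_1(X)\neq0$. Part (3) extends their vanishing theorem from $k\leq n/2$ to $k\leq n-2$.

\begin{theorem}\label{T2}
Let $n=2m\geq4$, and let $X\in\mathfrak X_n(k,\ep(n))$ have infinite fundamental group. Then\\
(1) $\chi(X)=0$, when $k\leq m$;\\
(2) $(-1)^m\chi(X)\geq0$, when $k=m+1$;\\
(3) $\chi(X)=0$, when $k\leq n-2$ and $n\geq n_0$.
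\end{theorem}

To pass beyond $k\approx n/2$ we have to improve the Bochner technique itself. Petersen and Wink \cite{PW} proved that oriented manifolds with $\lceil n/2\rceil$-positive curvature operator are rational homology spheres. Recently Wink \cite{Win} brought Thorpe's trick \cite{Tho} into this problem. For $n\geq6$ he replaced $\lceil n/2\rceil$ by $\lceil n/2\rceil+\ep$ for some $\ep>0$ depending on $n$, and by $4$ when $n=6$. In large dimensions we nearly double the threshold.

\begin{theorem}\label{T3}
Let $(X,g)$ be a compact Riemannian manifold of dimension $n\geq n_0$, even or odd.\\
(1) If the curvature operator is $n$-positive, then $b_p(X)=0$ for $3\leq p\leq n-3$.\\
(2) If the curvature operator is $(n-2)$-positive, then $b_p(X)=0$ for $1\leq p\leq n-1$.
\end{theorem}

\begin{remark}
The constant $n_0$ is explicit but very large. The proof gives $n_0=10^{71}$, and we have not tried to optimize it. Question B remains open for even $n$ with $6\leq n<n_0$; see Remark \ref{R1}.
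\end{remark}

The proof of Theorem \ref{T1} has two independent parts. In Section \ref{S3} we show that $\chi(X)\geq0$ as soon as the Weitzenb\"ock curvature is almost nonnegative on forms of \emph{odd} degree. The reason is that the heat operator of the connection Laplacian has nonnegative supertrace on every compact manifold, because $\det(1-h)\geq0$ for all $h\in O(n)$. Representing heat kernels by averages over holonomy is a classical idea (see \cite{Bis}), and so is the domination of heat traces \cite{HSU}. In Section \ref{S4} we prove the pointwise estimate which is needed for large $k$.

\section{Preliminaries}

\subsection{Curvature operator}

Let $V$ be a Euclidean space of dimension $n$. For real matrices we put $\ip{A,B}=\frac12\tr(A^TB)$ and $|A|^2=\ip{A,A}$. We write $\|A\|$ for the operator norm and $\|A\|_1$ for the trace norm. We identify $\Lambda^2V$ isometrically with $\so(V)$ by $u\wedge v=vu^T-uv^T$.

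An element $L\in\so(V)$ acts as a derivation on $\Lambda^pV$ and on $\Lambda^pV_\C$. In a suitable orthonormal basis,
$$L=\sum_jt_jJ_j,\qquad J_j=e_{2j-1}\wedge e_{2j},\qquad t_1\geq t_2\geq\cdots\geq0.$$
Diagonalizing $L$ over $\C$, one obtains the estimate of \cite{PW}: for $p\leq n/2$ and every $p$-form $\alpha$,
\begin{equation}\label{E1}
|L\alpha|\leq(t_1+\cdots+t_p)|\alpha|\leq\sqrt p\,|L||\alpha|.
\end{equation}

An algebraic curvature operator $\fR$ is a symmetric endomorphism of $\Lambda^2V$ satisfying the first Bianchi identity. Let $\Xi_i$ be an orthonormal eigenbasis of $\fR$, with eigenvalues $\la_i$. The Weitzenb\"ock curvature on $p$-forms is
$$\W_p=-\sum_i\la_i\Xi_i^2,\qquad\text{so that}\qquad\ip{\W_p\alpha,\alpha}=\sum_i\la_i|\Xi_i\alpha|^2.$$
On a Riemannian manifold the Hodge Laplacian is $\Delta=\nabla^*\nabla+\W_p$, and $\W_1=\Ric$ (see \cite{PW}). For $\fR=\Id$ one has $\W_p=p(n-p)$. The Hodge star of $V$ intertwines $\W_p$ and $\W_{n-p}$, so it suffices to estimate $\W_p$ for $p\leq n/2$.

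Put $\nu(\fR)=\sum_i\max\{-\la_i,0\}$. We call $c\geq0$ \emph{admissible in degree $p$} if
$$\W_p\geq-c\,\nu(\fR)$$
for every algebraic curvature operator $\fR$ on $V$. By (\ref{E1}), $c=p$ is admissible. With this value of $c$, the next lemma is the estimate of Petersen and Wink.

\begin{lemma}\label{L1}
If $c$ is admissible in degree $p$ and $kc\leq p(n-p)$, then
$$\W_p\geq p(n-p)\,\frac{\la_1+\cdots+\la_k}{k}.$$
\end{lemma}

\begin{proof}
Let $\bar\la\leq\la_k$ be the average of the lowest $k$ eigenvalues. Then $\nu(\fR-\la_k\Id)=k(\la_k-\bar\la)$. Therefore
$$\W_p\geq p(n-p)\la_k-ck(\la_k-\bar\la)\geq p(n-p)\bar\la.\qedhere$$
\end{proof}

For a quadratic form $q$ on $\Lambda^2V$ put $\fR(q)=\sum_i\la_iq(\Xi_i)$. We write $q\equiv\tilde q$ if $q$ and $\tilde q$ agree on all decomposable elements $u\wedge v$. For example, for every $b\in\so(V)$,
\begin{equation}\label{E2}
\ip{b,L}^2\equiv\ip{bLb^T,L},
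\end{equation}
since both sides equal $\ip{bu,v}^2$ at $L=u\wedge v$. The Bianchi identity will be used only through the following form of Thorpe's trick (cf.\ \cite{Tho,Win}).

\begin{lemma}\label{L2}
If $q\equiv\tilde q$ and $0\leq\tilde q(L)\leq c|L|^2$ for all $L$, then $\fR(q)\geq-c\,\nu(\fR)$.
\end{lemma}

\begin{proof}
The space $S^2(\Lambda^2V)$ is the orthogonal sum of the algebraic curvature operators and $\Lambda^4V$. Elements of $\Lambda^4V$, regarded as quadratic forms, vanish on decomposable elements. Hence the first component of $q-\tilde q$ has zero sectional curvature, and so it is zero. Thus $q-\tilde q$ is orthogonal to $\fR$, and $\fR(q)=\fR(\tilde q)\geq-c\,\nu(\fR)$.
\end{proof}

\subsection{Heat kernel estimate}

For $t>0$ let $Z_p(t)$ be the trace of $e^{-t\nabla^*\nabla}$ on the $p$-forms of $X$.

\begin{lemma}\label{L3}
There is a positive integer $N=N(n)$ such that $2^nZ_0(D^2)\leq N$ whenever $\diam(X,g)\leq D$ and $\Ric\geq-D^{-2}$.
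\end{lemma}

\begin{proof}
We may assume $D=1$. Let $H_t$ be the heat kernel on functions. The Harnack inequality of Li and Yau \cite{LY} gives $H_1(x,x)\leq C(n)H_2(y,x)$ for all $x,y\in X$. Integrating in $y$ gives $H_1(x,x)\mathrm{Vol}(g)\leq C(n)$. Hence $Z_0(1)\leq C(n)$.
\end{proof}

\section{Connection Laplacian and Euler number}\label{S3}

\subsection{Supertrace of $e^{-t\nabla^*\nabla}$}

\begin{proposition}\label{P1}
On every compact Riemannian manifold, and for every $t>0$,
$$\sum_{p=0}^n(-1)^pZ_p(t)\geq0\qquad\text{and}\qquad Z_p(t)\leq\binom npZ_0(t).$$
\end{proposition}

\begin{proof}
Let $F\to X$ be the orthonormal frame bundle, with structure group $O(n)$. Let $H_1,\dots,H_n$ be its standard horizontal fields, and let $V_i$ be the vertical fields generated by an orthonormal basis of $\so(n)$. For $s>0$ the operator
$$\mathcal L_s=-\sum_jH_j^2-s\sum_iV_i^2$$
is the Laplacian of an $O(n)$-invariant Riemannian metric on $F$. Its heat kernel $K_t$ is nonnegative.

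The $p$-forms on $X$ are the functions $f:F\to\Lambda^p\R^n$ with $f(uh)=(\Lambda^ph)^{-1}f(u)$. On such functions $\mathcal L_s$ acts as $\nabla^*\nabla+sp(n-p)$. The orthogonal projection onto them is
$$(\Pi f)(u)=\int_{O(n)}(\Lambda^ph)f(uh)\,dh,$$
where $dh$ is the normalized Haar measure, and $\Pi$ commutes with $\mathcal L_s$. Taking the trace of $\Pi e^{-t\mathcal L_s}$, we get
$$e^{-stp(n-p)}Z_p(t)=\int_{O(n)}\tr(\Lambda^ph)\,d\mu(h),\qquad d\mu(h)=\Big(\int_FK_t(uh,u)\,du\Big)dh.$$
The measure $\mu$ is nonnegative and independent of $p$. The case $p=0$ shows that its mass is $Z_0(t)$.

For $h\in O(n)$ we have $\tr(\Lambda^ph)\leq\binom np$ and
$$\sum_p(-1)^p\tr(\Lambda^ph)=\det(1-h)\geq0.$$
Indeed, the real eigenvalues of $1-h$ lie in $\{0,2\}$, and the others occur in conjugate pairs. Integrate these two inequalities against $\mu$ and let $s\to0$.
\end{proof}

\subsection{Weitzenb\"ock curvature and Euler number}

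\begin{theorem}\label{T4}
There is $\ep_0=\ep_0(n)>0$ such that the following holds for every compact connected Riemannian $n$-manifold with $\diam(X,g)\leq D$.\\
(1) If $\W_p\geq-\ep_0D^{-2}$ for all odd $p$, then $\chi(X)\geq0$.\\
(2) If $\W_p\geq-\ep_0D^{-2}$ for $p=1$ and for all even $p$, and $\pi_1(X)$ is infinite, then $\chi(X)\leq0$.
\end{theorem}

\begin{proof}
We may assume $D=1$ and $\ep_0\leq1$. In both cases $\Ric=\W_1\geq-\ep_0$.

(1) Put $Z(t)=\sum_{p\text{ odd}}Z_p(t)$. This function is positive and decreasing, and $Z(1)\leq N$ by Lemma \ref{L3} and Proposition \ref{P1}.

Since $(d+d^*)\alpha$ is a sum of $n$ terms of norms $|\nabla_{e_j}\alpha|$, we have $|(d+d^*)\alpha|^2\leq n|\nabla\alpha|^2$. Hence $\Delta\leq n\nabla^*\nabla$ as quadratic forms. The min-max principle and Proposition \ref{P1} give
$$\Tr_{\rm even}e^{-t\Delta}\geq\sum_{p\text{ even}}Z_p(nt)\geq Z(nt).$$
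On odd forms $\Delta\geq\nabla^*\nabla-\ep_0$, so $\Tr_{\rm odd}e^{-t\Delta}\leq e^{\ep_0t}Z(t)$. The McKean--Singer formula \cite{MS} now gives, for all $t\geq1$,
\begin{equation}\label{E3}
\chi(X)=\Tr_{\rm even}e^{-t\Delta}-\Tr_{\rm odd}e^{-t\Delta}\geq-\big(Z(t)-Z(nt)\big)-(e^{\ep_0t}-1)N.
\end{equation}
The $2N$ differences $Z(n^j)-Z(n^{j+1})$, $0\leq j<2N$, add up to at most $N$. So one of them is at most $\frac12$, and we take $t=n^j$ for this $j$. If $\ep_0\leq n^{-2N}/(4N)$, then $(e^{\ep_0t}-1)N<\frac12$, and (\ref{E3}) gives $\chi(X)>-1$. Since $\chi(X)$ is an integer, $\chi(X)\geq0$.

(2) We use a standard covering argument. By Kapovitch and Wilking \cite{KW}, if $\ep_0$ is small in terms of $n$, then $\pi_1(X)$ has a nilpotent subgroup of index at most $w=w(n)$. This subgroup is infinite and finitely generated, so it maps onto $\mathbb Z$. (If $b_1(X)\neq0$, one can simply use $\pi_1(X)$ itself.) The preimage of $3N\mathbb Z$ defines a connected cover $X'$ of degree $d$, with $3N\leq d\leq3Nw$.

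The manifold $X'$ is a union of $d$ closed balls of radius $1$, so its diameter is at most $D'=6Nw$. Assume $\ep_0\leq D'^{-2}$. Applying Lemma \ref{L3} and Proposition \ref{P1} to $X'$, we get
$$d\,\chi(X)=\chi(X')\leq\sum_{p\text{ even}}b_p(X')\leq\Tr_{\rm even}e^{-D'^2\Delta}\leq eN<d.$$
Hence $\chi(X)\leq0$.
\end{proof}

\section{Curvature operator with a partial lower bound}\label{S4}

In this section we improve the admissible constant $c=p$. It is essential that the improvement does not depend on $n$.

\begin{theorem}\label{T5}
Let $1\leq p\leq n/2$. The following constants are admissible in degree $p$:\\
(1) $c=0.495\,p+2\cdot10^7$;\\
(2) $c=p-2^{-12}p^{-5}$, when $p\geq3$.
\end{theorem}

\begin{corollary}\label{C1}
Let $n\geq n_0=10^{71}$, $3\leq p\leq n-3$ and $k\leq n$. Then
$$\W_p\geq p(n-p)\,\frac{\la_1+\cdots+\la_k}{k}.$$
\end{corollary}

\begin{proof}
We may assume $p\leq n/2$. By Lemma \ref{L1}, it suffices to find an admissible $c$ with $nc\leq p(n-p)$. If $p\geq4\cdot10^9$, the constant in (1) is at most $p/2$, which is enough. If $p<4\cdot10^9$, the constant in (2) works, because $n\geq2^{12}p^7$.
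\end{proof}

We deduce the results of the introduction first. The proof of Theorem \ref{T5} occupies the rest of the section.

\begin{proof}[\textbf{Proof of Theorems \ref{T1} and \ref{T2}}]
Put $\ep(n)=\ep_0(n)/n^2$. By Lemma \ref{L1} with $c=p$, and by Corollary \ref{C1}, a manifold in $\mathfrak X_n(k,\ep(n))$ satisfies $\W_p\geq-\ep_0D^{-2}$ in the following degrees:
\begin{itemize}
\item all $p$, if $k\leq m$;
\item all $p\neq m$, if $k=m+1$;
\item all $p\neq2,n-2$, if $k\leq n-1$ and $n\geq n_0$;
\item all $p$, if $k\leq n-2$ and $n\geq n_0$.
\end{itemize}
In each case of Theorem \ref{T1} these degrees include all odd ones, so Theorem \ref{T4}(1) applies. For Theorem \ref{T2}(1) and (3), we use both parts of Theorem \ref{T4}. For Theorem \ref{T2}(2), we use its first part when $m$ is even and its second part when $m$ is odd.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
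Corollary \ref{C1} gives $\W_p>0$ for $3\leq p\leq n-3$ in both cases. In case (2), Lemma \ref{L1} with $c=p$ also gives $\W_p>0$ for $p=1,2$, and hence for $p=n-2,n-1$. By the Bochner formula, the harmonic forms of these degrees vanish.
\end{proof}

The proof of Theorem \ref{T5}(1) goes as follows. Suppose that a complex form is nearly an eigenvector of every $L\in\so(V)$, in the sense that its variances are bounded. Then the quadratic form $|L\psi|^2$ has at most one large eigenvalue, and we reduce that eigenvalue by more than half without leaving the class of the form modulo $\equiv$. Afterwards we move an arbitrary eigenform of $\W_p$ into this position by an element of $SO(n,\C)$.

\subsection{Clifford identities}

Let $e_j\wedge$ and $\iota_j$ denote exterior and interior multiplication on $\Lambda^*V_\C$. The $2n$ operators
$$c_j=e_j\wedge+\,\iota_j,\qquad\hat c_j=i(e_j\wedge-\,\iota_j)$$
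are self-adjoint, anticommute, and have square $1$. List them as $\gamma_1,\dots,\gamma_{2n}$, with the $c_j$ first. For a real skew $2n\times2n$ matrix $B$ put $\sq(B)=\frac i4\sum B_{rs}\gamma_r\gamma_s$. This operator is self-adjoint. We need three standard properties of the spin representation:
\begin{itemize}
\item[(a)] $[\sq(B),\sq(B')]=i\,\sq([B,B'])$.
\item[(b)] $\|\sq(B)\|\leq\frac14\|B\|_1$, as one sees from the normal form of $B$.
\item[(c)] The symmetrized product $\frac12(\sq(B)\sq(B')+\sq(B')\sq(B))$ is the scalar $\frac14\ip{B,B'}$ plus a quartic part. The quartic part is computed by multiplying in the exterior algebra of $V\oplus V$.
\end{itemize}

For real $n\times n$ matrices $L$ (skew) and $Z$ (symmetric), define
$$\sA(L)=\sq\begin{pmatrix}L&0\\0&L\end{pmatrix},\qquad\sB_1(L)=\sq\begin{pmatrix}L&0\\0&-L\end{pmatrix},$$
$$\sB_2(L)=\sq\begin{pmatrix}0&L\\L&0\end{pmatrix},\qquad\sC(Z)=\sq\begin{pmatrix}0&Z\\-Z&0\end{pmatrix}.$$
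Then $\sA(L)$ is $i$ times the derivation $L$. In particular, $\W_p=\sum\la_i\sA(\Xi_i)^2$.

Fix a unit vector $\psi\in\Lambda^pV_\C$, with $p\leq n/2$, and put
$$Q(L)=|\sA(L)\psi|^2,\qquad P(L)=\tfrac12\big(|\sB_1(L)\psi|^2+|\sB_2(L)\psi|^2\big),\qquad G(Z)=|\sC(Z)\psi|^2.$$
We write $Q(L,L')$ for the symmetric bilinear form of $Q$. Define the \emph{mean} $a\in\so(V)$ and the \emph{variance} of $\psi$ by
$$\ip{a,L}=\ip{\psi,\sA(L)\psi},\qquad\Var(L)=Q(L)-\ip{a,L}^2\geq0.$$
Write $a=\sum\mu_jJ_j$ in normal form, and put $w_j=\sA(J_j)$. The $w_j$ commute, their eigenvalues lie in $\{0,\pm1\}$, and $\mu_j=\ip{\psi,w_j\psi}$. Together with (\ref{E1}) this gives
\begin{equation}\label{E4}
0\leq\mu_j\leq1,\qquad|a|^2=\sum_j\mu_j^2\leq\sum_j\mu_j\leq p.
\end{equation}
Finally, put $TL=aLa^T$ and $\{a,L\}=aL+La$. The operator $T$ is symmetric on $\so(V)$, and $\|T\|\leq1$.

\begin{lemma}\label{L4}
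As quadratic forms in $L$,
\begin{gather}
Q(TL)+P(TL)\equiv|TL|^2,\label{E5}\\
2Q(L,TL)+\tfrac12Q([a,L])+\tfrac12G(\{a,L\})+P([a,L])\equiv|aL|^2+|La|^2.\label{E6}
\end{gather}
\end{lemma}

\begin{proof}
We use (c). The scalar part of the left side of (\ref{E5}) is $|TL|^2$. The scalar part of the left side of (\ref{E6}) is
$$\ip{L,TL}+\tfrac34|[a,L]|^2+\tfrac14|\{a,L\}|^2=|aL|^2+|La|^2,$$
because $\ip{aL,La}=\ip{L,TL}$. It remains to show that the quartic parts vanish when $L=u\wedge v$.

Put $u'=au$ and $v'=av$. Then
$$TL=u'\wedge v',\qquad[a,L]=u'\wedge v+u\wedge v',\qquad\{a,L\}=(uv'^T+v'u^T)-(u'v^T+vu'^T).$$
We compute in the exterior algebra of $V\oplus V$, marking vectors of the second summand by a hat. We omit a common factor $-i/2$. Then $\sA(L)$, $\sB_1(L)$ and $\sB_2(L)$ are represented by $uv+\hat u\hat v$, $uv-\hat u\hat v$ and $u\hat v+\hat uv$. Since
$$(uv+\hat u\hat v)^2+\tfrac12(uv-\hat u\hat v)^2+\tfrac12(u\hat v+\hat uv)^2=(2-1-1)\,uv\hat u\hat v=0,$$
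the quartic part of $Q+P$ vanishes on every decomposable element. In particular it vanishes on $TL$, which proves (\ref{E5}).

For (\ref{E6}), put
$$Y_1=u'v+uv',\quad Y_2=\hat u'\hat v+\hat u\hat v',\quad Y_3=u\hat v'+\hat u'v,\quad Y_4=\hat uv'+u'\hat v.$$
The operators $\sA([a,L])$, $\sB_1([a,L])$, $\sB_2([a,L])$ and $\sC(\{a,L\})$ are represented by $Y_1+Y_2$, $Y_1-Y_2$, $Y_3+Y_4$ and $Y_4-Y_3$. So the quartic part is
$$2(uv+\hat u\hat v)(u'v'+\hat u'\hat v')+Y_1^2+Y_2^2+Y_3^2+Y_4^2.$$
This is zero, because
$$Y_1^2=-2uvu'v',\quad Y_2^2=-2\hat u\hat v\hat u'\hat v',\quad Y_3^2=-2uv\hat u'\hat v',\quad Y_4^2=-2\hat u\hat vu'v'.\qedhere$$
\end{proof}

For self-adjoint operators $S_1,S_2$, expanding $|(S_1\pm iS_2)\psi|^2\geq0$ gives the uncertainty inequality
$$|S_1\psi|^2+|S_2\psi|^2\geq|\ip{\psi,[S_1,S_2]\psi}|.$$
By (a), the commutators $[\sA(L),\sA(L')]$ and $[\sB_l(L),\sB_l(L')]$, $l=1,2$, all equal $i\sA([L,L'])$. Subtracting the means in the case of $\sA$, and using $\ip{a,[L,L']}=\ip{[a,L],L'}$, we obtain
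\begin{equation}\label{E7}
\Var(L)+\Var(L')\geq|\ip{[a,L],L'}|,\qquad P(L)+P(L')\geq|\ip{[a,L],L'}|.
\end{equation}

\subsection{Forms of bounded variance}

\begin{proposition}\label{P2}
Suppose that $\Var(L)\leq K|L|^2$ for all $L\in\so(V)$. Then there is a quadratic form $\tilde Q\equiv Q$ such that
$$\tfrac1{500}|[a,L]|^2\leq\tilde Q(L)\leq(0.49\,p+3K+1)|L|^2.$$
\end{proposition}

\begin{proof}
Let $f_j$ be a unitary eigenbasis of the Hermitian matrix $ia$. By (\ref{E4}), its eigenvalues $x_j$ lie in $[-1,1]$. For a real symmetric polynomial $\phi(x,y)$ with $\phi(-x,-y)=\phi(x,y)$, let $[\phi]$ be the quadratic form on $\so(V)$ whose operator has eigenvalue $\phi(x_j,x_l)$ on $f_j\wedge f_l$. Put $\sigma=(x+y)^2$ and $r=xy$. Then
$$|[a,L]|^2=[\sigma],\qquad\ip{TL,L}=[-r],\qquad|aL|^2+|La|^2=[x^2+y^2],\qquad|TL|^2=[r^2].$$

\emph{Step 1: definition of $\tilde Q$.} Put
\begin{align*}
\mathcal S(L)={}&\Var\big(L+\tfr{1}{18}TL\big)+\tfr{17}{324}\Var(TL)+\tfr1{36}\Var([a,L])\\
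&+\tfr1{36}G(\{a,L\})+\tfr1{18}P([a,L])+\tfr1{18}P(TL).
\end{align*}
Replacing $\Var$ by $Q$ in this expression adds
$$\mathcal M(L)=\ip{a+\tfrac1{18}Ta,L}^2+\tfrac{17}{324}\ip{Ta,L}^2,$$
since $\ip{a,[a,L]}=0$. The sum $\mathcal S+\mathcal M$ equals $Q$ plus $\frac1{18}$ times the sum of the left sides of (\ref{E5}) and (\ref{E6}). Hence
$$\mathcal S+\mathcal M\equiv Q+\tfrac1{18}[x^2+y^2+r^2].$$
The matrix $iTa$ has eigenvalue $x_j^3$ on $f_j$. So (\ref{E2}) gives $\ip{a,L}^2\equiv[-r]$ and
$$\mathcal M\equiv\Big[-r\big(1+\tfrac{x^2}{18}\big)\big(1+\tfrac{y^2}{18}\big)-\tfrac{17}{324}r^3\Big]=\Big[-r-\tfrac r{18}(x^2+y^2+r^2)\Big].$$
It follows that $Q\equiv\tilde Q$, where
\begin{equation}\label{E8}
\tilde Q(L)=\mathcal S(L)+0.49\ip{a,L}^2-[E](L),\qquad E=0.51\,r+\tfrac1{18}(1+r)(x^2+y^2+r^2).
\end{equation}

\emph{Step 2: lower bound.} Apply the first inequality in (\ref{E7}) to $L+\frac1{18}TL$ and $\frac16[a,L]$. Apply the second to $TL$ and $[a,L]$. This gives
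$$\mathcal S\geq\Big[\tfrac16\sigma\big(1-\tfrac r{18}\big)+\tfrac1{18}\sigma r\Big].$$
Substituting $x^2+y^2=\sigma-2r$ in (\ref{E8}), we get $\tilde Q\geq[\phi]$, where
$$\phi=\sigma\big(\tfrac19-\tfrac r{108}\big)-r\big(0.51-\tfrac1{18}(1+r)(2-r)\big).$$
If $-1\leq r\leq0$, then $(1+r)(2-r)\leq2$, and so $\phi\geq\sigma/9$. If $0\leq r\leq1$, then $(1+r)(2-r)\geq2$ and $r\leq\sigma/4$, and so
$$\phi\geq\sigma\Big(\tfrac{11}{108}-\tfrac14\big(0.51-\tfrac19\big)\Big)\geq\frac\sigma{500}.$$
This proves the lower bound.

\emph{Step 3: upper bound.} We have $|TL|\leq|L|$ and $|[a,L]|\leq2|L|$. So the three variance terms in $\mathcal S$ contribute at most $\frac{414}{324}K|L|^2\leq2K|L|^2$. Also $-E\leq1$. Put
$$U(L)=\tfrac1{36}G(\{a,L\})+\tfrac1{18}P(TL).$$
It remains to prove that
\begin{equation}\label{E9}
0.49\ip{a,L}^2+\tfrac1{18}P([a,L])+U(L)\leq(0.49\,p+K)|L|^2.
\end{equation}
We may assume $a\neq0$.

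By (b), $\|\sB_l(L)\|\leq\frac12\|L\|_1$ and $\|\sC(Z)\|\leq\frac12\|Z\|_1$. By H\"older's inequality, each of $\|aL\|_1$, $\|La\|_1$ and $\|TL\|_1$ is at most $2|a||L|$. Hence
\begin{equation}\label{E10}
\tfrac1{18}P([a,L])\leq\tfrac29|a|^2|L|^2,\qquad U(L)\leq\big(\tfrac4{36}+\tfrac1{18}\big)|a|^2|L|^2=\tfrac16|a|^2|L|^2.
\end{equation}

We need a better bound for $U(a)$. Let $\pi_j$ be the orthogonal projection onto the plane of $J_j$. Then $\{a,a\}=-2\sum\mu_j^2\pi_j$ and $Ta=\sum\mu_j^3J_j$. Let $O_j$ denote one of the three families $\sB_1(J_j)$, $\sB_2(J_j)$, $\sC(\pi_j)$. On the exterior algebra of the $j$-th plane, $O_j$ is an involution on the even part and vanishes on the odd part, while the reverse is true for $w_j$. Operators belonging to different planes commute. So the $O_j$ and $w_j$ have a common eigenbasis, in which
$$|O_j|=1-w_j^2\leq1-w_j.$$
Therefore, whenever $0\leq z_j\leq\mu_j^2$,
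\begin{align*}
\Big|\sum z_jO_j\psi\Big|^2&\leq\Big|\sum\mu_j^2(1-w_j)\psi\Big|^2=\Big(\sum\mu_j^2(1-\mu_j)\Big)^2+\Var\Big(\sum\mu_j^2J_j\Big)\\
&\leq|a|^2\Big(\sum\mu_j^2(1-\mu_j)^2+K\Big)\leq|a|^2\Big(\frac{p-|a|^2}4+K\Big).
\end{align*}
In the last step we used $\mu_j(1-\mu_j)\leq\frac14$ and (\ref{E4}). Consequently,
\begin{equation}\label{E11}
U(a)\leq\tfrac16|a|^2\Big(\frac{p-|a|^2}4+K\Big).
\end{equation}

Now write $L=L'+L''$, with $L'\in\R a$ and $L''\perp a$. Then $[a,L]=[a,L'']$ and $U(L)\leq6U(L')+\frac65U(L'')$. By (\ref{E10}) and (\ref{E11}), the left side of (\ref{E9}) is at most
$$\Big(0.49|a|^2+\frac{p-|a|^2}4+K\Big)|L'|^2+\big(\tfrac29+\tfrac15\big)|a|^2|L''|^2.$$
Since $|a|^2\leq p$ and $\frac29+\frac15<0.49$, inequality (\ref{E9}) follows.
\end{proof}

\subsection{Forms of large degree}

To make the variance bounded, we maximize a penalized form of the length function of Kempf and Ness \cite{KN}.

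\begin{proof}[\textbf{Proof of Theorem \ref{T5}(1)}]
Let $\alpha\neq0$ satisfy $\W_p\alpha=\la\alpha$. Put $M=10^6$, and consider on $SO(n,\C)$ the function
$$f(g)=\log|g\alpha|^2-M\tr(gg^*).$$
Since $|g\alpha|\leq\|g\|^p|\alpha|$, this function attains its maximum. It is invariant under left multiplication by $SO(n)$. By the polar decomposition, the maximum is attained at some $g=e^{iB}$ with $B\in\so(V)$. We use the notation of the previous subsections for $\psi=g\alpha/|g\alpha|$.

For each $L\in\so(V)$, the function
$$t\longmapsto\log|e^{t\sA(L)}\psi|^2-M\tr(e^{2itL}e^{2iB})$$
differs from $f(e^{itL}g)$ by a constant, so it is maximal at $t=0$. Its first and second derivatives give
\begin{equation}\label{E12}
ia=2M\sinh(2iB),\qquad\Var(L)\leq M\tr(L^TLe^{2iB}).
\end{equation}
In particular, $B$ commutes with $a$. The eigenvalues $\xi_j$ of $iB$ are related to those of $ia$ by $x_j=2M\sinh2\xi_j$. Hence
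\begin{equation}\label{E13}
|\xi_j|\leq\frac1{4M},\qquad|\xi_j+\xi_l|\leq\frac{|x_j+x_l|}{4M}.
\end{equation}
Thus $\|e^{2iB}\|\leq\frac32$, and (\ref{E12}) gives $\Var(L)\leq K|L|^2$ with $K=3M$.

Write $gLg^{-1}=CL+iSL$, where $C=\cos(\ad_B)$ and $S=\sin(\ad_B)$ are real operators on $\so(V)$. The eigenvalues of $C$ and $iS$ on $f_j\wedge f_l$ are $\cosh(\xi_j+\xi_l)$ and $\sinh(\xi_j+\xi_l)$. So (\ref{E13}) gives
\begin{equation}\label{E14}
\|C\|^2\leq2,\qquad|SL|\leq\frac{|[a,L]|}M,\qquad|CL-L|\leq\frac{|[a,L]|}M.
\end{equation}
We have $g\W_pg^{-1}\psi=\la\psi$, and
$$g\W_pg^{-1}=\sum_i\la_i\big(\sA(C\Xi_i)+i\sA(S\Xi_i)\big)^2.$$
Pairing with $\psi$ and taking real parts, we find that $\la=\fR(q)$, where
$$q(L)=Q(CL)-Q(SL)=\ip{a,L}^2+\Var(CL)-\Var(SL).$$
The second equality holds because $[B,a]=0$.

Put $\delta=\frac1{200}$. Then $\Var(CL)\geq(1-\delta)\Var(L)-\delta^{-1}\Var(CL-L)$. Using (\ref{E14}) and (\ref{E4}), we obtain
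$$-\frac{201K}{M^2}|[a,L]|^2\leq q(L)-(1-\delta)Q(L)\leq(\delta p+2K)|L|^2.$$
Let $\tilde Q$ be given by Proposition \ref{P2}, and put
$$\tilde q=q-(1-\delta)Q+(1-\delta)\tilde Q\equiv q.$$
Since $201K/M^2=603\cdot10^{-6}<(1-\delta)/500$, we have
$$0\leq\tilde q(L)\leq(0.495\,p+5K+1)|L|^2.$$
As $5K+1\leq2\cdot10^7$, Lemma \ref{L2} gives $\la\geq-(0.495\,p+2\cdot10^7)\,\nu(\fR)$.
\end{proof}

\subsection{Forms of fixed degree}

For Theorem \ref{T5}(2) we show that a form which nearly attains equality in (\ref{E1}) is close to the real part of a complex volume form on a $2p$-plane. For such forms a single $4$-form improves the estimate. The improvement in \cite{Win} is allowed to depend on $n$, so we give a complete argument.

\begin{proof}[\textbf{Proof of Theorem \ref{T5}(2)}]
Put $\delta=2^{-12}p^{-5}$. Let $\alpha$ be a real unit $p$-form with $\W_p\alpha=\la\alpha$. If $|L\alpha|^2\leq(p-\delta)|L|^2$ for all $L$, then $\la\geq-(p-\delta)\nu(\fR)$, as required. So suppose that $|L\alpha|^2>p-\delta$ for some $L=\sum t_jJ_j$ with $|L|=1$.

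Put $J=J_1+\cdots+J_p$. By (\ref{E1}), $t_1+\cdots+t_p\geq\sqrt{p-\delta}$, and hence
$$|L-J/\sqrt p|^2\leq2-2\sqrt{1-\delta/p}\leq2\delta/p.$$
Using (\ref{E1}) again, we get $|J\alpha|\geq\sqrt p\,(\sqrt{p-\delta}-\sqrt{2\delta})$.

On $\Lambda^pV_\C$ the operator $\sA(J)$ has simple eigenvalues $p$ and $-p$, with unit eigenvectors
$$\Omega=2^{-p/2}(e_1+ie_2)\wedge\cdots\wedge(e_{2p-1}+ie_{2p})\qquad\text{and}\qquad\bar\Omega.$$
Its other eigenvalues lie in $[1-p,p-1]$. So $|J\alpha|^2\leq p^2-(2p-1)(1-2|\ip{\Omega,\alpha}|^2)$. Comparing the two bounds, we find
$$1-2|\ip{\Omega,\alpha}|^2\leq\delta+2\sqrt{2p\delta}\leq4\sqrt{p\delta}=\frac1{16p^2}.$$

Now change the orthonormal basis, and with it $\Omega$ and $J$, so as to maximize $\re\ip{\Omega,\alpha}$. The orbit $O(n)\Omega$ is invariant under multiplication by unit complex numbers, so $z=\ip{\Omega,\alpha}$ is real and positive. We obtain
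$$\alpha=z(\Omega+\bar\Omega)+\beta,\qquad z\geq\tfrac12,\qquad|\beta|\leq\tfrac1{4p}.$$
For $L\in\so(V)$, the form $L\Omega$ lies in the eigenspaces of $\sA(J)$ with eigenvalues at least $p-2>0$. So it is orthogonal to $\bar\Omega$ and to every $L'\bar\Omega$. Also $\re\ip{L\Omega,\Omega}=0$, and maximality gives $\re\ip{L\Omega,\alpha}=0$. Therefore
\begin{equation}\label{E15}
\re\ip{L\Omega,\beta}=0\qquad\text{for all }L\in\so(V).
\end{equation}
Pairing the equation $\W_p\alpha=\la\alpha$ with $\Omega$, we get $\la=\fR(q)$, where
$$q(L)=z^{-1}\re\ip{L\Omega,L\alpha}=|L\Omega|^2+z^{-1}\re\ip{L\Omega,L\beta}.$$

Let $V_0$ be the span of $e_1,\dots,e_{2p}$, and let $\mathfrak u(p)^\perp$ be the orthogonal complement of $\mathfrak u(p)$ in $\so(V_0)$. The following five summands of $\so(V)$ diagonalize the quadratic forms below, with the eigenvalues shown.
$$\begin{array}{c|ccccc}
&\R J&\mathfrak{su}(p)&\mathfrak u(p)^\perp&V_0\wedge V_0^\perp&\so(V_0^\perp)\\\hline
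|L\Omega|^2&p&0&1&1/2&0\\
\ip{J,L}^2&p&0&0&0&0\\
\ip{JLJ^T,L}&1&1&-1&0&0\\\hline
q_0(L)&(p+1)/2&1/2&1/2&1/2&0
\end{array}$$
Here $q_0(L)=|L\Omega|^2-\frac12\big(\ip{J,L}^2-\ip{JLJ^T,L}\big)$, so $q_0(L)\equiv|L\Omega|^2$ by (\ref{E2}).

Write $L=L_0+L_1$, with $L_0\in\mathfrak{su}(p)\oplus\so(V_0^\perp)$ and $L_1$ orthogonal to this subalgebra. Since $L_0\Omega=0$, equation (\ref{E15}) gives
$$\re\ip{L_1\Omega,L_0\beta}=-\re\ip{[L_0,L_1]\Omega,\beta}=0.$$
Hence $q\equiv\tilde q$, where
$$\tilde q(L)=q_0(L)+z^{-1}\re\ip{L_1\Omega,L_1\beta}.$$
By (\ref{E1}), the last term has absolute value at most $z^{-1}p|\beta||L_1|^2\leq\frac12|L_1|^2$. The table now shows that
$$0\leq\tilde q(L)\leq\big(\tfrac p2+1\big)|L|^2\leq(p-\delta)|L|^2,$$
since $p\geq3$. Lemma \ref{L2} completes the proof.
\end{proof}

\begin{remark}\label{R1}
Let $\omega_1,\omega_2$ be orthonormal self-dual $2$-forms on $\R^4\subset V$. Then $\fR_0=\omega_1\otimes\omega_1-\omega_2\otimes\omega_2$ is an algebraic curvature operator with $\nu(\fR_0)=1$. Its Weitzenb\"ock curvature has expectation $-2$ on $\omega_1\wedge e_5\wedge\cdots\wedge e_{p+2}$. So no constant below $2$ is admissible in degrees $2\leq p\leq n/2$.

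We do not know whether $c=2$ is always admissible. If it is, then Theorem \ref{T4} and Lemma \ref{L1} answer Question B for all even $n\geq8$. Dimension $6$ needs a different idea. There $\Id+5\fR_0$ has $\la_1+\cdots+\la_5=0$, while its Weitzenb\"ock curvature has expectation $-1$ on $\omega_1\wedge e_5$.
\end{remark}

\end{document}
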